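# Pro-$p$ link groups and $p$-homology groups of closed orbits

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
1. String links and random pro-$p$ link groups
2. Switches and finite type invariants
3. Equidistribution of links of closed orbits
4. Distribution of the $p$-homology groups of $p$-fold cyclic branched covers
5. Distribution of the Iwasawa invariants

## Introduction

Let $L$ be an ordered oriented link in $S^3$ with $n\ge2$ components, and let $p$ be a prime. The pro-$p$ completion of the group of $L$ is
$$\widehat{G_L}=\langle x_1,\dots,x_n\mid [x_1,y_1]=\dots=[x_n,y_n]=1\rangle ,$$
with meridians $x_i$ and longitudes $y_i$. Hillman, Matei and Morishita [HMM] treated it as the counterpart of the Galois group of the maximal $p$-extension of $\mathbf Q$ unramified outside $n$ primes. They derived from it the $p$-homology and the Iwasawa invariants of the cyclic covers branched along $L$. In number theory one next asks how such objects are distributed as the primes vary. The knots which play the part of the primes are the closed orbits of a hyperbolic flow, ordered by period. In this paper we determine the distribution of $\widehat{G_L}$, to every depth and for every $p$ and $n$, as $L$ runs over the $n$-tuples of closed orbits.

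Answering a question of Mazur, McMullen [Mc] proved that closed orbits obey the Chebotarev law. This has been extended to modular knots, compact groups and branched covers ([U1], [U2], [GUW]). That law describes one moving orbit in the complement of fixed ones. It does not reach Milnor invariants such as $\mu(1122)$, in which every index is repeated, and the higher $p$-homology depends on these. The same difficulty appears in arithmetic as the spin of a prime [FIMR]. There Boston and Ellenberg [BE] conjectured a distribution for a fixed number of ramified primes, and proposed a model built from a random pro-$p$ braid. For links, statistical results on Iwasawa invariants and Alexander polynomials concern special families ([DR], [Ra]). For pairs of closed orbits, averages of linking numbers are known (see [CS]).

Our main result (Theorem 3.1.2) applies to the modular knots ordered by hyperbolic length, to the closed orbits of the monodromy of any fibered hyperbolic link, and to any one-dimensional hyperbolic basic set in $S^3$ other than a single orbit. It says that **modulo any integer, all finite type invariants of $n$ closed orbits are jointly distributed as for the closure of a Haar random string link.** The precise statement also covers invariants, such as Milnor's, which are of finite type only on string links. In particular $\widehat{G_L}$, with its meridians and longitudes, converges in distribution to the group of a Haar random pure pro-$p$ braid. Thus the topological form of the Boston–Ellenberg model holds, and the limit does not depend on the flow.

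We then compute the limit laws of the invariants of [HMM]. The $\mathfrak p^k$-ranks of the $p$-fold branched cover form an explicit Markov chain (Theorem 4.2.1). The Iwasawa $\mu$-invariant vanishes with density one, and
$$\sum_{j\ge0}\operatorname{dens}\{\lambda=2j\}\,u^j=\prod_{\substack{1\le i\le n-1\\ i\ \mathrm{odd}}}\frac{1-p^{-i}}{1-p^{-i}u}$$
(Theorem 5.1.1). We obtain no error terms, and we do not treat the homology prime to $p$.

The proof alters the symbolic codes of the orbits at finitely many distant places. The effect on the link is not local, and it depends on all the other strands. However, by a calculus of Goussarov [Go], its highest order part involves only the linking numbers of certain loops, and these can be prescribed. We choose them so that this part is a generalized inner product. An estimate of Babai, Nisan and Szegedy [BNS] then removes the terms which we cannot control. Lemma 1.1.3 transfers the conclusion to the non-abelian groups of string links without using the Goussarov–Habiro conjecture.

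*Notation.* We write $\widehat F$ for the free pro-$p$ group on $x_1,\dots,x_n$. The terms of the lower central series and of the lower central $p$-series of $G$ are $G^{(k)}$ and $G^{(k,p)}$. We put $\widehat\Lambda=\mathbf Z_p[[X]]$ and $t=1+X$. A bar denotes the involution $t\mapsto t^{-1}$, and $A^*$ is the conjugate transpose of $A$.

## 1. String links and random pro-$p$ link groups

**1.1.** *Finite quotients of the string link monoid.* Let $\mathcal L_N$ be the monoid of string links with $N$ strings. Let $J_k\subset\mathbf Z[\mathcal L_N]$ be the ideal spanned by the singular string links with $k$ double points, each double point being resolved as positive minus negative. Modulo $J_{k+1}$, such an element depends only on its chord diagram.

For $D\ge1$ and $q\ge2$, let $\Gamma_N(D,q)$ be the image of $\mathcal L_N$ in the finite ring $\mathbf Z[\mathcal L_N]/(q,J_{D+1})$. It is a group, because every string link lies in $1+J_1$ and $J_1$ is nilpotent in this ring.

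**Definition 1.1.1.** A complex valued invariant $\varphi$ of $n$-component links is *continuous* if its composite with the closure map on $\mathcal L_n$ factors through some $\Gamma_n(D,q)$. Its mean over this group is denoted by $\mathbf E\varphi$.

The mean does not depend on $D$ and $q$. Any function of the residues of finitely many integral finite type link invariants is continuous.

We use the following facts on claspers and $C_k$-equivalence. For the first two see [Ha, §§3–6] and [MY, §3]. For the third see [BN1], [Li] and [HM, §4].

**(1.1.2)**

1. The quotient $\mathcal L_N/C_{d+1}$ is a group, trivial for $d=0$. Two $C_{d+1}$-equivalent string links are congruent modulo $J_{d+1}$.
2. The $C_d$-trivial classes form a central subgroup $Z_d(N)$ of this group. Surgery on any string link along a simple tree clasper $\tau$ with $d+1$ leaves multiplies its class by an element $[\tau]\in Z_d(N)$. This element depends only on the abstract tree, the arrangement of its leaves along the strings, and a sign recording the twisting of its edges. These elements generate $Z_d(N)$.
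3. The Milnor number $\mu(I)$ is an integral invariant of string links which vanishes on $J_{|I|}$. Distinguish $d+1$ strings, numbered $0,\dots,d$, and let $\boldsymbol\mu$ be the vector of the $\mu(I)$ for all orderings $I$ of these strings. Let $B\subset Z_d(N)$ be generated by the trees with one leaf on each distinguished string. Then $\boldsymbol\mu$ embeds $B$ as a direct summand of its target, and $\boldsymbol\mu(Ab)=\boldsymbol\mu(A)+\boldsymbol\mu(b)$ for $b\in B$. The group $B$ is generated by linear trees. Up to inversion, the linear tree with leaves $0,\dots,d$ in this order gives the pure braid
$$\beta=[\dots[[A_{01},A_{12}],A_{23}],\dots,A_{d-1,d}],$$
where the $A_{ij}$ are the standard generators.

For $0\le j\le d$, let $f_j$ delete string $j$ and restore it as a trivial string in front of all the others. The $f_j$ are commuting idempotent endomorphisms of $\mathcal L_N/C_{d+1}$. For $S\subset\{0,\dots,d\}$ put $f_S=\prod_{j\in S}f_j$.

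**Lemma 1.1.3.** *Let $\Gamma$ be a finite quotient of $\mathcal L_N/C_{d+1}$ whose exponent divides $e\ge2$. The image of a string link $A$ in $\Gamma$ is determined by $\boldsymbol\mu(A)\bmod e$ together with the images of the $f_S(A)$, $S\ne\emptyset$, in $\Gamma\times\Gamma_N(d,e)$.*

*Proof.* Put $A_{-1}=A$ and $A_j=f_j(A_{j-1})^{-1}A_{j-1}$. Then $A=Wb$, where $W$ is a fixed word in the $f_S(A)$ with $S\neq\emptyset$, and $b=A_d$ is killed by every $f_j$.

Suppose that $b$ is $C_k$-trivial, with $k\le d$. Its class in $Z_k(N)$ is fixed by $\prod_j(1-f_j)$. Now $f_j$ kills $[\tau]$ if $\tau$ has a leaf on string $j$, and fixes it otherwise. So the class of $b$ is a combination of trees meeting all $d+1$ distinguished strings. There are none if $k<d$. By induction on $k$ we get $b\in B$.

The given data determine $W$ in $\Gamma$, and they determine $\boldsymbol\mu(b)=\boldsymbol\mu(A)-\boldsymbol\mu(W)$ modulo $e$. Hence they determine $b$ modulo $B^e$. ∎

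**1.2.** *Pro-$p$ braids.* Let $P_n$ be the compact group of automorphisms $\alpha$ of $\widehat F$ which fix $x_1\cdots x_n$ and have the form $\alpha(x_i)=y_ix_iy_i^{-1}$. Each $y_i$ is unique up to right multiplication by a $p$-adic power of $x_i$. The *longitude* is the choice with exponent sum zero in $x_i$. Put
$$G_\alpha=\langle x_1,\dots,x_n\mid[x_1,y_1]=\dots=[x_n,y_n]=1\rangle .$$
The Artin representation sends a string link to an element $\alpha\in P_n$, and $G_\alpha$ is the pro-$p$ group of its closure. Habegger and Lin [HL] proved the following.

**(1.2.1)** Let $k\ge2$, and let $\eta_1,\dots,\eta_n$ be elements of degree $k$ of the free Lie ring on the $x_i$ with $\sum[x_i,\eta_i]=0$. Then some string link has longitudes $y_i\in\widehat F^{(k)}$ with leading terms $\eta_i$.

All systems of linking numbers also occur. Conversely, the condition $\alpha(x_1\cdots x_n)=x_1\cdots x_n$ imposes these same equations, over $\mathbf Z_p$, on the leading terms of any $\alpha\in P_n$. Hence the string links are dense in $P_n$.

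The image of $\alpha$ in a finite continuous quotient of $P_n$ depends on finitely many Milnor numbers modulo a power of $p$. So this quotient is a quotient of some $\Gamma_n(D,q)$. We conclude:

**(1.2.2)** A link invariant given by a locally constant function on $P_n$ is continuous, and its mean is the Haar integral of that function.

## 2. Switches and finite type invariants

**2.1.** *Switch graphs.* A *switch graph* $\Theta$ is an embedded graph obtained from a string link by choosing disjoint subarcs $e_s^0$ and attaching to each a second arc $e_s^1$ with the same ends. The indices $s$ are the *sites*. Keeping one arc at each site gives a string link, called a *state*. We write $\operatorname{lk}(s,s')$ for the linking number of the cycles $e_s^1-e_s^0$ and $e_{s'}^1-e_{s'}^0$.

Partition the sites into $m$ blocks, which may be empty. For a set $S$ of blocks, let $\Theta_S$ be the state which uses $e_s^1$ exactly at the sites in these blocks. Put
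$$[\Theta]=\sum_S(-1)^{m-|S|}\Theta_S .$$
The next lemma is Goussarov's theorem ([Go], [BN2]) with its leading term.

**Lemma 2.1.1.** *We have $[\Theta]\in J_{\lceil m/2\rceil}$. If $m=2d$, then modulo $J_{d+1}$*
$$[\Theta]\equiv\sum\operatorname{lk}(s_1,s_1')\cdots\operatorname{lk}(s_d,s_d')\cdot(\text{the diagram with chords }s_1s_1',\dots,s_ds_d').$$
*The sum runs over the sets of $d$ unordered pairs which together contain one site from each block.*

*Proof.* We allow $k$ double points away from the sites, raise the filtration degrees by $k$, and use induction on $m$. The case $m=0$ is clear.

Fix a block. For each of its sites $s$, move $e_s^1$ by a homotopy to a close parallel of $e_s^0$. At the end $[\Theta]=0$. A crossing change during the homotopy either has no effect, or alters $[\Theta]$ by $\pm[\Theta']$. Here $\Theta'$ has one more double point, and the one or two blocks involved in the crossing are frozen in the states which contain it. The first assertion follows by induction.

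If $m=2d$, the terms with only one frozen block lie in $J_{k+d+1}$. The remaining terms come from crossings of $e_s^1$ with an arc $e_{s'}^i$ of another block, and they carry the extra sign $(-1)^{1-i}$. Their signed number is $\operatorname{lk}(s,s')$. The linking numbers of the unfrozen sites do not change, so induction gives the formula. ∎

**2.2.** *A mixing family of switches.* We first recall the estimate of [BNS].

**Lemma 2.2.1.** *Let $\xi_1,\dots,\xi_m$ be independent and uniform in $\{0,1\}^M$, and let $Q=\sum_{i=1}^M\pm\,\xi_{1,i}\cdots\xi_{m,i}$ with any fixed signs. Let $C$ be an intersection of events, each defined without reference to one of the $\xi_j$. Then*
$$\bigl|\Pr(C\text{ and }Q\equiv c\bmod e)-e^{-1}\Pr(C)\bigr|\le\vartheta^M ,$$
*where $\vartheta<1$ depends only on $m$ and $e$.*

*Proof.* Let $\omega^e=1$ and $\omega\ne1$. Apply the Cauchy–Schwarz inequality once for each $\xi_j$. With independent copies $\xi_j'$ this gives
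$$|\mathbf E(1_C\,\omega^Q)|^{2^m}\le\mathbf E\,\omega^{\sum_i\pm\prod_j(\xi_{j,i}-\xi'_{j,i})}=\bigl(1-2^{-m}(1-\operatorname{Re}\omega)\bigr)^M .$$
Now use Fourier inversion modulo $e$. ∎

A *scheme* is a finite set of sites, arranged in a given order along $n$ strings and partitioned into *clusters* $\{a^+,b\}$ or $\{a^+,a^-,b\}$. Each cluster has two variables with values in $\{0,1\}$. One sets the state at $b$, and the other sets the state at both $a^+$ and $a^-$. A switch graph with these sites is *admissible* if sites in different clusters have linking number zero and, in each cluster,
$$\operatorname{lk}(a^+,b)=\pm1,\qquad\operatorname{lk}(a^-,b)=-\operatorname{lk}(a^+,b).$$
We write $\Theta(\xi)$ for the state given by a value $\xi$ of the variables.

**Theorem 2.2.2.** *Given $n,D,q$ and $\delta>0$, there is a scheme with the following property. For every admissible $\Theta$ and uniform $\xi$, the law of $\Theta(\xi)$ in $\Gamma_n(D,q)$ is within $\delta$ of the uniform law in total variation.*

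*Proof.* Let $\Gamma_N^d$ be the quotient of $\Gamma_N(D,q)$ by $C_{d+1}$-equivalence. Thus $\Gamma_n^0=1$ and $\Gamma_n^D=\Gamma_n(D,q)$.

An *arrangement* is a choice of $d+1$ disjoint subarcs of the $n$ strings, numbered $0,\dots,d$. The linear tree with one leaf on each, in this order, defines a central element $g\in\Gamma_n^d$ up to inversion. By (1.1.2), applied after cutting the strings as in Step 1 below, these finitely many elements generate the kernel of $\Gamma_n^d\to\Gamma_n^{d-1}$.

For each $1\le d\le D$ and each arrangement, introduce clusters indexed by $(k,i)$, with $1\le k\le d$ and $1\le i\le M$. Place $b_{k,i}$ on arc $k$ and $a^+_{1,i}$ on arc $0$. There is no site $a^-_{1,i}$. For $k\ge2$, place $a^-_{k,i}$ and $a^+_{k,i}$ immediately before and after $b_{k-1,i}$. The arcs of different arrangements are taken disjoint. This defines the scheme.

We claim that the law of $\Theta(\xi)$ in $\Gamma_n^d$ is invariant under $g$, up to an error which tends to zero as $M\to\infty$, uniformly in $\Theta$. A law which has all these invariances exactly is uniform, by induction on $d$. So the claim implies the theorem by compactness. To prove it, fix an arrangement and freeze the variables of all the others.

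*Step 1: cutting.* Remove from the ambient ball thin fingers which run from its boundary to the ends of the $d+1$ arcs. What remains is a ball containing a switch graph $\Psi$ with $N=n+2d+2$ strings. Our arcs are now its distinguished strings $0,\dots,d$.

Restoring the fingers defines a map $\kappa:\mathcal L_N\to\mathcal L_n$ with $\kappa\Psi(\xi)=\Theta(\xi)$. It preserves the ideals $J_k$ and $C_k$-equivalence, so it induces a map of sets $\Gamma_N^d\to\Gamma_n^d$. By (1.1.2), after replacing $g$ by $g^{-1}$ if necessary,
$$\kappa(A\beta^j)=\kappa(A)g^j .\tag{2.2.3}$$

*Step 2: the leading term.* Collect the variables into vectors $\xi_1,\dots,\xi_{2d}\in\{0,1\}^M$, where $\xi_{2k-1,i}$ controls $a^\pm_{k,i}$ and $\xi_{2k,i}$ controls $b_{k,i}$. For $S\subset\{1,\dots,2d\}$, obtain $\xi_S$ by setting the vectors outside $S$ equal to zero. Apply Lemma 2.1.1, taking as the $j$-th block the sites which $\xi_j$ puts in state $1$. The other sites are frozen in state $0$.

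A nonzero term chooses, for each $k$, an index $i_k$ and a chord from $a^\pm_{k,i_k}$ to $b_{k,i_k}$. If $i_k\ne i_{k-1}$, no chord ends between $a^-_{k,i_k}$ and $a^+_{k,i_k}$, so these two choices cancel. Only the terms with $i_1=\dots=i_d$ remain.

For each common index, the remaining terms sum to $\pm[\dots[c_1,c_2],\dots,c_d]$, where $c_k$ is a horizontal chord joining strings $k-1$ and $k$. This bracket is $\pm(\beta-1)$ modulo $J_{d+1}$. Hence
$$\sum_S(-1)^{|S|}\boldsymbol\mu(\Psi(\xi_S))=Q(\xi)\,\boldsymbol\mu(\beta),\tag{2.2.4}$$
with $Q$ as in Lemma 2.2.1.

*Step 3: the other terms.* Let $e\ge2$ be a multiple of the exponent of $\Gamma_N^d$, and put $A(\xi)=\Psi(\xi)\beta^{-Q(\xi)}$. By (2.2.4), $\boldsymbol\mu(A(\xi))$ is a sum of $2^{2d}-1$ functions, each independent of some $\xi_j$. Every $f_j$ kills $\beta$ and erases the sites on string $j$. So each $f_S(A(\xi))$ with $S\ne\emptyset$ is also independent of some $\xi_j$.

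By Lemma 1.1.3, each level set of $\xi\mapsto A(\xi)\in\Gamma_N^d$ is therefore a disjoint union of sets $C$ as in Lemma 2.2.1. Their number is bounded independently of $M$ and $\Theta$. Thus $Q\bmod e$ is asymptotically uniform and independent of $A(\xi)$. By (2.2.3) we have $\Theta(\xi)=\kappa(A(\xi))g^{Q(\xi)}$, which proves the claim. ∎

## 3. Equidistribution of links of closed orbits

**3.1.** *Horseshoes.* By a *horseshoe* we mean a template in $S^3$ with one branch line $I$ and a finite or countable set $\mathcal A$ of at least two bands. Band $a$ leaves $I$ along a subarc $I_a$ and returns onto the whole of $I$ from the other side. The arcs $I_a$ are disjoint, the returning bands are stacked in layers, and the bands are otherwise disjoint. Closed orbits correspond to primitive cyclic words in $\mathcal A$.

The length of a word $w$ is $\ell(w)=\sum_{i<|w|}\rho(\sigma^iw^\infty)$, where $\sigma$ is the shift and $\rho$ is a function on $\mathcal A^{\mathbf N}$. Let $\Pi(T)$ count the closed orbits of length at most $T$. We assume:

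- **(H1)** $\rho\ge\rho_0>0$. Moreover, for some $\theta<1$, the values of $\rho$ at sequences with the same first $k\ge1$ letters differ by $O(\theta^k)$.
- **(H2)** For some $h>0$, either $\Pi(T)\sim e^{hT}/hT$, or all lengths lie in a discrete subgroup of $\mathbf R$ and $\Pi(T)\asymp e^{hT}/T$.
- **(H3)** $\sum_{a\in\mathcal A}e^{-h'\ell(a)}<\infty$ for some $0<h'<h$.

**Examples 3.1.1.** (1) Modular links are Lorenz links [Gh]. Take the blocks $L^aR^b$ as letters, and $\rho=\log|(\mathsf G^2)'|$ for the Gauss map $\mathsf G$. Then $\ell$ is the hyperbolic length, (H2) is the prime geodesic theorem with $h=1$, and (H3) holds for $h'>1/2$.

(2) Consider a one-dimensional hyperbolic basic set of a smooth flow in $S^3$, other than a single orbit, or the suspension of the monodromy of a fibered hyperbolic link. Its closed orbits are carried by a template [BW], and their periods are sums of a Hölder function [Bo]. The first returns to one Markov rectangle form a horseshoe. The orbit segments which avoid this rectangle have a smaller growth rate. This gives (H3), and shows that the omitted closed orbits have density zero. Condition (H2) is the prime orbit theorem [PP].

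Let $\Omega(T)$ be the set of ordered $n$-tuples of distinct closed orbits of length at most $T$. The *density* of a set of links is the limit of its proportion in $\Omega(T)$.

**Theorem 3.1.2.** *For every horseshoe satisfying* (H1)–(H3) *and every continuous invariant $\varphi$ of $n$-component links,*
$$\lim_{T\to\infty}\frac1{\#\Omega(T)}\sum_{L\in\Omega(T)}\varphi(L)=\mathbf E\varphi .$$

The *type of depth $k$* of $L$ is the isomorphism class of $\widehat{G_L}/\widehat{G_L}^{(k,p)}$ together with the conjugacy classes of its $n$ meridian–longitude pairs. By (1.2.2) we obtain the following.

**Corollary 3.1.3.** *The density of each type of depth $k$ is the Haar measure of the set of $\alpha\in P_n$ for which $G_\alpha$ has this type. In particular, the type of every link occurs with positive density.*

The trivial link gives a solution of the minimal ramification problem for closed orbits. Every finite $p$-group on $n$ generators is the group of a cover of $S^3$ unbranched outside $L$, for a positive proportion of the $n$-tuples $L$.

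**3.2.** *Typical words.* Choose $n$ orbits of length at most $T$ independently and uniformly. They are distinct with probability tending to one.

**Lemma 3.2.1.** *Fix $m\ge1$.*

(1) *The expected number of $m$-tuples of disjoint occurrences of words $z_1,\dots,z_m$ in one orbit is $O(T^m\prod e^{-h\ell(z_i)})$, uniformly in the $z_i$.*

(2) *There is $c>0$ such that, for each fixed word $u$, the following hold with probability tending to one.*

- (a) *Each orbit has at least $cT$ letters.*
- (b) *No word of at least $\sqrt T$ letters occurs twice in the $n$ orbits.*
- (c) *When an orbit is cut into $m$ nearly equal segments, each contains at least $cTe^{-h\ell(u)}$ occurrences of $u$.*

*Proof.* By (H1) we have $\ell(vw)=\ell(v)+\ell(w)+O(1)$. By (H2), there are $O(e^{hT})$ words of length at most $T$. So $\sum_we^{-s\ell(w)}$ converges for $s>h$. It diverges at $s=h$, again by (H2).

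For (1), the $m$ gaps between the occurrences have total length at most $T-\sum\ell(z_i)+O(1)$. They can be filled in $O(T^{m-1}e^{hT}\prod e^{-h\ell(z_i)})$ ways. Divide by $\Pi(T)$.

By (H3), at most $e^{h'T}C^{\epsilon T}$ words of length at most $T$ have at most $\epsilon T$ letters. For small $\epsilon$ this proves (a).

A repetition as in (b) yields two disjoint occurrences of a word $z$ with $\lfloor\sqrt T/2\rfloor$ letters. Indeed, if the given occurrences overlap, one shifts by a multiple of their period. By (1), the expected number of such pairs is $O(T^2\sum_ze^{-2h\ell(z)})$, which tends to zero.

For (c), the convergence properties above and (H3) show that $-h\rho$ has pressure zero. Hence there is an ergodic invariant probability measure $\mathfrak m$ with $\mathfrak m[w]\asymp e^{-h\ell(w)}$ for all cylinders $[w]$ (see [MU]). Call a word of $j$ letters *poor* if it contains fewer than $j\,\mathfrak m[u]/2$ occurrences of $u$. The total measure of the poor words tends to zero as $j\to\infty$. By (1), the expected number of positions at which a poor word starts is $O(T)$ times this measure.

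So, for large $j$ and with probability as near one as we wish, at least half of the $j$-letter windows in each segment are not poor. An occurrence of $u$ lies in at most $j$ windows. Together with (a), this gives (c) with a constant independent of $u$. ∎

**3.3.** *Realizing a scheme.* Fix a scheme with $m$ sites. For letters $a\ne a'$, let $\operatorname{sgn}(a,a')=\pm1$ record the order of $I_a$ and $I_{a'}$, and let $\varepsilon(a,a')=\pm1$ record the order of their layers. Put $o(a)=\pm1$ according as band $a$ preserves or reverses the orientation of $I$, and extend $o$ multiplicatively to words.

Choose two letters $0,1$, and call the four two-letter words in them *tags*. We order the tags in two ways. The *left order* compares $\dots av$ and $\dots a'v$ by the sign $\varepsilon(a,a')o(v)$. The *right order* compares $vc\dots$ and $vc'\dots$ by the sign $o(v)\operatorname{sgn}(c,c')$. List the tags as $l_1<\dots<l_4$ in the first order and as $r_1<\dots<r_4$ in the second.

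Let $k$ be large. Give each cluster its own *marker* $w=0^k1y1$, where $y\in\{0,1\}^{k-1}$. Two distinct occurrences of markers never overlap. Write $w_s$ for the marker of the cluster of $s$. With $w=w_s$, define
$$U_s^0=(l\,w\,r)(l'\,w\,r')(l'\,w\,r'),\qquad U_s^1=(l\,w\,r')(l'\,w\,r)(l'\,w\,r').$$
Here $(l,l',r,r')=(l_3,l_1,r_3,r_1)$ for a site $a^+$, and $(l_2,l_4,r_2,r_4)$ for a site $b$. For $a^-$ we use the words of $a^+$ with the two states interchanged.

Replacing $U_s^0$ by $U_s^1$ in a cyclic word exchanges the two pieces between the three displayed markers. This is Ukkonen's transposition [Uk]. Corresponding positions have the same future up to the end of the next marker. So by (H1) the length changes by $O(\theta^k)$.

A *marking* of an $n$-tuple $L$ of cyclic words consists of a value $\xi$ of the variables and disjoint occurrences of the words $U_s^{\xi(s)}$. These occurrences must lie on the components, and in the cyclic order, prescribed by the scheme. Changing $\xi$ to $\xi'$ produces another marked tuple $L(\xi')$. We call the set of all these marked tuples a *cube*.

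Put $R=\lceil4\sqrt T\rceil$. A marked tuple is *clean* if Lemma 3.2.1(2b) holds, the gaps between the marked words have more than $3R$ letters, and the following happens for no sites $s\ne s'$ and no word $z$ with $|z|<R$:

**(3.3.1)** The last marker at $s$ is followed by $zw_{s'}$, and the first marker at $s'$ is preceded by $w_sz$.

**Proposition 3.3.2.** *Let $T$ be large in terms of $k$. If a cube contains a clean tuple, then its members are links of distinct closed orbits, and they are the closures of the states of one admissible switch graph.*

*Proof.* *The graph.* Consider the windows of $R$ consecutive letters in all the $L(\xi)$. Each meets at most one marked word. If windows at two different positions were equal, they would agree on a stretch of at least $\sqrt T$ letters which avoids the marked words in both. This is excluded. In particular the words in each $L(\xi)$ are primitive and distinct.

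Form the graph whose vertices are these windows and whose edges are the windows of $R+1$ letters. A position has two different windows exactly when its window contains a place at which some $U_s^0$ and $U_s^1$ differ. For each $s$, these positions form an interval. So the graph consists of $n$ circles with one doubled arc at each site.

Place each vertex in the subarc of $I$ with that itinerary, and draw each edge in the band of its first letter. The edges in one band have compatibly ordered ends, so this embeds the graph. Moving the points of $L(\xi)$ within these subarcs is an isotopy onto the corresponding circles of the graph. Cutting each circle just before its first site gives a switch graph whose states close to the $L(\xi)$.

*A formula for the linking numbers.* For $|z|\le R+1$, let $\Delta_s(z)$ be the change in the number of occurrences of $z$ when $s$ passes from state $0$ to state $1$. The coefficient of an edge $z$ in $e_s^1-e_s^0$ is $\Delta_s(z)$.

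Draw the finitely many bands in use flat apart from half twists, arriving side by side and then spreading over $I$. Take two disjoint edges, in bands $a$ and $a'$. Away from the spreading zone, their signed crossing number depends only on $a$ and $a'$. In that zone they cross exactly when $a\ne a'$ and the order of their ends is opposite to the side by side order.

Thus the signed crossing number is a function of $(a,a')$ plus, when $a\neq a'$, the term $\frac12\varepsilon(a,a')o(v)\operatorname{sgn}(c,c')$. Here the edges begin with $avc$ and $a'vc'$, where $c\ne c'$, and the overall sign of $\varepsilon$ is suitably chosen. Since $\Delta_s(a)=0$ for every letter $a$, we obtain
$$\operatorname{lk}(s,s')=\frac14\sum_v\sum_{a\ne a',\ c\ne c'}\varepsilon(a,a')\,o(v)\operatorname{sgn}(c,c')\,\Delta_s(avc)\,\Delta_{s'}(a'vc').\tag{3.3.3}$$

*Evaluation.* Consider an occurrence of $avc$ in which $v$ covers none of the three markers at $s$. It lies in one of the three pieces bounded by these markers, the bounding markers being included. These pieces are the same in both states, so such occurrences cancel in $\Delta_s$. We therefore need only count pairs of occurrences in which $v$ covers a marker at $s$ in the first and a marker at $s'$ in the second.

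For such a pair, choose the two markers so that their offset in $v$ is minimal. Suppose that it is not zero, say with $w_s$ first. Then $v$ contains $w_szw_{s'}$. If this $w_s$ were not the last marker at $s$, the next one would begin four letters after it. As markers do not overlap, $v$ would cover that one too, with a smaller offset. Likewise $w_{s'}$ is the first marker at $s'$. This gives (3.3.1), a condition which does not depend on $\xi$ and is excluded.

So the offset is zero. It follows that $\operatorname{lk}(s,s')=0$ for sites in different clusters.

Now let $s=a^+$ and $s'=b$ lie in one cluster. Their tags are different. So each of the nine pairs of markers gives exactly one term, and its sign is $o(w)$ times the signs comparing the left tags and the right tags. A change of state alters the formal sum of the pairs of tags by $-(l-l')\otimes(r-r')$. Hence the sum in (3.3.3) is $o(w)$ times the product of two factors, each equal to
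$$\operatorname{sgn}(3-2)-\operatorname{sgn}(3-4)-\operatorname{sgn}(1-2)+\operatorname{sgn}(1-4)=2 .$$
Thus $\operatorname{lk}(a^+,b)=\pm1$. Interchanging the states reverses the sign, which gives the value for $a^-$. ∎

**3.4.** *Proof of Theorem 3.1.2.* Suppose that $|\varphi|\le1$ and that $\varphi$ factors through $\Gamma_n(D,q)$. Given $\delta>0$, take the scheme of Theorem 2.2.2, and then take $k$ large. Put $W=\prod_se^{-h\ell(U_s^0)}$, and let $\omega(L)$ be the number of markings of $L$. By Lemma 3.2.1(2c), with probability tending to one,
$$\omega(L)\ge c_1T^mW,\tag{3.4.1}$$
where $c_1>0$ does not depend on $k$.

Choose $L$ at random, and then choose one of its markings uniformly. Let $\eta=O(\theta^k)$ bound the change of length within a cube. Call the marked tuple *good* if it is clean, satisfies (3.4.1), and has all lengths at most $T-\eta$. In the discrete case of (H2) we omit the last condition, since for large $k$ the lengths cannot change at all.

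The length condition fails with probability $O(\theta^k)+o(1)$. Only $O_k(RT^{m-1})$ markings of $L$ have a short gap. Among the others, Lemma 3.2.1(1) bounds the expected number which satisfy (3.3.1) by
$$O\Bigl(T^mW\sum_{s,s'}e^{-h\ell(w_s)-h\ell(w_{s'})}\sum_ze^{-2h\ell(z)}\Bigr)=O(T^mWe^{-h\rho_0k}),$$
with constants independent of $k$. Comparing this with (3.4.1), we see that the marked tuple is good with probability at least $1-\delta$, if first $k$ and then $T$ is large.

The cubes partition the marked tuples. If a cube contains a good tuple, then all its members lie in $\Omega(T)$, by Proposition 3.3.2 and the length condition. Changing the state affects only $O_k(T^{m-1})$ markings, so $\omega$ is constant on this cube up to a factor $1+o(1)$. Conditionally on the cube, $\xi$ is therefore asymptotically uniform.

By Proposition 3.3.2 and Theorem 2.2.2, the conditional mean of $\varphi$ on each such cube is $\mathbf E\varphi+O(\delta)+o(1)$. Averaging over the cubes and letting $\delta\to0$ proves the theorem. ∎

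## 4. Distribution of the $p$-homology groups of $p$-fold cyclic branched covers

**4.1.** *A Hermitian form of the Traldi matrix.* Let $X_\infty$ be the total linking cover of $S^3\setminus L$, and let $\psi:\mathbf Z_p[[\widehat F]]\to\widehat\Lambda$ send each $x_i$ to $t$. By [HMM, Theorem 3.2.2 and (5.1.1)], the reduced Traldi matrix $(\psi\partial_j[x_i,y_i])$ presents $(H_1(X_\infty)\otimes\widehat\Lambda)\oplus\widehat\Lambda$. Here $\partial_j$ is the Fox derivative.

**Theorem 4.1.1.** *There is a continuous map $H$ from $P_n$ to the additive group of Hermitian matrices of size $n-1$ over $\widehat\Lambda$, which carries Haar measure to Haar measure. If $\alpha$ comes from a string link with closure $L$, then $XH(\alpha)$ presents $H_1(X_\infty)\otimes\widehat\Lambda$.*

*Proof.* Normalize the $y_i$ by $\psi(y_i)=1$, and put $Y=(\psi\partial_jy_i)$. The reduced Traldi matrix is $XY$, and the Burau matrix $(\psi\partial_j\alpha(x_i))$ is $\mathsf B=1-XY$. Let $\mathbf 1$ be the column of ones and $v=(1,t,\dots,t^{n-1})$. The fundamental formula of the Fox calculus gives $Y\mathbf 1=0$. Since $\alpha$ fixes $x_1\cdots x_n$, we have $vY=0$.

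We need the unitarity of $\mathsf B$ (compare [KLW]). Represent $\widehat F$ by
$$x_i\mapsto\begin{pmatrix}1&a_i&c_i\\0&t&b_i\\0&0&1\end{pmatrix}.$$
Composition with $\alpha$ replaces the vectors $a,b$ by $\overline{\mathsf B}a,\mathsf Bb$. It preserves the conjugacy invariants $a_ib_i-Xc_i$. It also preserves the corner entry $\sum c_i+\sum_{i<j}t^{j-i-1}a_ib_j$ of the image of $x_1\cdots x_n$. Hence $\mathsf B^*U\mathsf B=U$, where $U$ is upper unitriangular with $U_{ij}=Xt^{j-i-1}$ for $i<j$. One checks that
$$U-t^{-1}U^*=(1-t^{-1})v^*v,\qquad\mathbf 1^{\mathsf T}U=v,\qquad(U^{-1})_{ij}=-X\quad(i<j).\tag{4.1.2}$$

Put $Z=tUY$. By (4.1.2) we have $Z^*=Y^*U$, and unitarity becomes
$$Z-Z^*=\bar X\,Z^*U^{-1}Z .$$
So $Z$ has zero row and column sums. Thus $Z=EZ_0E^{\mathsf T}$, where $E$ has columns $\mathbf e_i-\mathbf e_n$ for $i<n$, and $Z_0$ is the upper left block of $Z$. It follows that
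$$Z_0-Z_0^*=Z_0^*SZ_0,\qquad S=\bar X\,E^{\mathsf T}U^{-1}E .$$
By (4.1.2), $S^*=-S$ and $S_{ii}=t^{-1}-t$. Let $K$ be upper triangular, with diagonal entries $\bar X$ and with the entries of $S$ above the diagonal. Then $K-K^*=S$ and $K\equiv0\bmod X$. Define
$$H=Z_0(1+KZ_0)^{-1}.$$
We have $(1+KZ_0)^*(H-H^*)(1+KZ_0)=Z_0-Z_0^*-Z_0^*SZ_0=0$, so $H$ is Hermitian. The matrix $XY$ is equivalent to $XH\oplus0$. Cancelling a free summand over the complete local ring $\widehat\Lambda$ gives the assertion on the presentation.

It remains to find the law of $H$. Suppose that $\gamma\in P_n$ has $Y(\gamma)\equiv X^jC\bmod X^{j+1}$. By the chain rule, multiplication by $\gamma$ changes $H$, modulo $X^{j+1}$, by $X^j$ times the upper left block $C_0$ of $C$. The leading coefficient of a Hermitian matrix divisible by $X^j$ is symmetric for even $j$ and alternating for odd $j$. So it suffices to realize a basis of such matrices as blocks $C_0$. The uniformity of $H\bmod X^j$ then follows by induction on $j$.

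For $j=0$ we use linking numbers. For $j\ge1$, put $\mathsf d=\operatorname{ad}x_n$ in the free Lie ring, and let $a,b<n$. By the Leibniz rule, $[x_a,\mathsf d^jx_b]+(-1)^j[x_b,\mathsf d^jx_a]$ lies in the image of $\mathsf d$. So does $[x_a,\mathsf d^jx_a]$ when $j$ is even. Hence (1.2.1) applies with a suitable $\eta_n$. The Fox gradient of $\mathsf d^jx_b$ specializes to $X^j(\mathbf e_b-\mathbf e_n)$. In terms of matrix units we obtain $C_0=E_{ab}+(-1)^jE_{ba}$, and also $C_0=E_{aa}$ for even $j$. ∎

**4.2.** *The $\mathfrak p^k$-ranks.* Let $M$ be the $p$-fold cyclic cover branched along $L$. Let $\zeta$ be a primitive $p$-th root of unity, and put $\mathcal O=\mathbf Z_p[\zeta]$ and $\mathfrak p=(\zeta-1)$. As in [HMM], let
$$e_k=\dim_{\mathbf F_p}\mathfrak p^{k-1}H_1(M,\mathbf Z_p)/\mathfrak p^kH_1(M,\mathbf Z_p),$$
so that $e_1=n-1$.

Write $(m)=\prod_{i=1}^m(1-p^{-i})$ and $\langle m\rangle=\prod_{i=1}^m(1-p^{-2i})$. By the classical counts [Ma], a uniform symmetric, respectively alternating, matrix of size $m$ over $\mathbf F_p$ has corank $r$ with probability
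$$\operatorname{Sym}(m,r)=\frac{p^{-r(r+1)/2}\,(m)}{(r)\,\langle\lfloor(m-r)/2\rfloor\rangle},\qquad\operatorname{Alt}(m,r)=\frac{p^{-r(r-1)/2}\,(m)}{(r)\,\langle(m-r)/2\rangle}.$$
The second is taken to be zero when $m-r$ is odd.

**Theorem 4.2.1.** *The group $H_1(M,\mathbf Z_p)$ is finite with density one. For $n-1=r_1\ge\dots\ge r_k\ge0$, the links with $e_j=r_j$ for all $j\le k$ have density*
$$\prod_{j=1}^{k-1}\mathsf P_j(r_j,r_{j+1}),\qquad\mathsf P_j=\begin{cases}\operatorname{Sym}&\text{if }j\text{ is odd or }p=2,\\ \operatorname{Alt}&\text{otherwise.}\end{cases}$$

*Proof.* By [HMM, Theorem 4.1.1], the matrix $(\zeta-1)H|_{t=\zeta}$ presents $H_1(M,\mathbf Z_p)$. So each $e_j$ is locally constant on $P_n$. By Theorems 3.1.2 and 4.1.1, we may take $H|_{t=\zeta}$ to be a Haar random Hermitian matrix over $\mathcal O$. The rest is the usual elimination for such matrices, whose cokernels are studied in [Le].

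The reduction modulo $\mathfrak p$ is uniform symmetric, and its corank is $e_2$. Split off a maximal invertible block. The Schur complement is uniform among the Hermitian matrices of size $e_2$ divisible by $\mathfrak p$.

For $p=2$, division by $2$ gives a Haar symmetric matrix again. For odd $p$, division by $\zeta-\zeta^{-1}$ gives a Haar skew-Hermitian matrix. Its reduction is uniform alternating and has corank $e_3$, and the next step returns to a Hermitian matrix. This proves the formula. The chain reaches zero almost surely, which gives the finiteness. ∎

## 5. Distribution of the Iwasawa invariants

**5.1.** *The $\lambda$- and $\mu$-invariants.* Let $M_j$ be the $p^j$-fold cyclic cover branched along $L$. By Theorem 4.1.1, the $p$-adic Hosokawa series of [HMM] is $\det H$ up to a unit. Its Weierstrass invariants are $\lambda(L;p)$ and $\mu(L;p)$.

**Theorem 5.1.1.** *With density one, $\mu(L;p)=0$, all the groups $H_1(M_j,\mathbf Z_p)$ are finite, and there is a constant $\nu(L;p)$ with*
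$$\operatorname{ord}_p|H_1(M_j,\mathbf Z_p)|=(n-1+\lambda(L;p))\,j+\nu(L;p)\qquad(j\gg0).$$
*The limit law of $\lambda(L;p)/2$ has generating function*
$$\prod_{\substack{1\le i\le n-1\\ i\ \mathrm{odd}}}\frac{1-p^{-i}}{1-p^{-i}u}.$$

*Proof.* The condition that $\mu=0$ and $\lambda$ has a given value is open and closed in $P_n$. So we may compute with a Haar Hermitian matrix $H$ of size $m=n-1$ over $\mathbf F_p[[X]]$. The fixed ring of the involution is $\mathbf F_p[[X\bar X]]$. Hence $\lambda=\operatorname{ord}_X\det H$ is even or infinite. For $0<u<1$ put $f(u)=\mathbf E\,u^{\lambda/2}$, with $u^\infty=0$.

On $V=\ker(H\bmod X)$, the expression $X^{-1}v^*Hw\bmod X$ is a well defined alternating form. Given $H\bmod X$, this form is uniform. Consider
$$\chi=\sum_W(-1)^rp^{r(r-1)/2},\qquad r=\dim W,$$
summed over the totally isotropic subspaces $W\subset V$. This is minus the reduced Euler characteristic of the poset of nonzero such subspaces. If the form has a nonzero radical, the poset is contractible and $\chi=0$. Otherwise $\dim V=\lambda=2j$ for some $j$, and $\chi=(-1)^jp^{j^2}$ by the Solomon–Tits theorem. With $m'=\lfloor m/2\rfloor$, the $q$-binomial theorem gives
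$$\mathbf E(\chi u^{\lambda/2})=\sum_j\operatorname{Sym}(m,2j)\operatorname{Alt}(2j,0)\,p^{j^2}(-u)^j=\frac{(m)}{\langle m'\rangle}\prod_{i=1}^{m'}(1-p^{-2i}u).$$

On the other hand, fix $W\subset\mathbf F_p^m$ of dimension $r$, and put $g=X1_r\oplus1_{m-r}$ in an adapted basis. Then $W$ is a totally isotropic subspace of $V$ exactly when $H=g^*H'g$ with $H'$ integral and Hermitian. This event has probability $p^{-rm}$. Conditionally on it, $H'$ is Haar distributed and $\lambda(H)=\lambda(H')+2r$. Therefore
$$\mathbf E(\chi u^{\lambda/2})=f(u)\sum_r\binom mr_{\!p}\,p^{r(r-1)/2-rm}(-u)^r=f(u)\prod_{i=1}^m(1-p^{-i}u).$$
Comparing the two expressions gives the stated function $f$. Since $f(u)\to1$ as $u\to1$, we have $\mu=0$ with density one.

If $\mu=0$ and $\lambda\le k$, then $\det H$ can vanish at $t=\zeta'$, for a $p$-power root of unity $\zeta'$, only if $\zeta'$ has degree at most $k$. There are finitely many such $\zeta'$, and at each of them $\det H\ne0$ almost surely. Bounding $\lambda$ and these finitely many valuations defines open and closed conditions of measure arbitrarily near one. Under these conditions all the groups $H_1(M_j,\mathbf Z_p)$ are finite. The growth formula is now [HMM, Theorem 5.1.7]. ∎

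**5.2.** *Examples.*

1. For pairs of closed orbits, and also for triples, $\lambda(L;p)=2j$ with density $(1-p^{-1})p^{-j}$.

2. For pairs and $p=2$, the group $H_1(M,\mathbf Z_2)$ is cyclic of order $2^a$ with density $2^{-a}$, for $a\ge1$. For odd $p$ we have $H_1(M,\mathbf Z_p)\simeq\mathcal O/\mathfrak p^{2j+1}$ with density $(1-p^{-1})p^{-j}$, and even exponents do not occur. In particular, the criterion (4.2.2.2) of [HMM] holds only for $p=2$.

3. Call a triple *Borromean modulo $p$* if its three linking numbers vanish modulo $p$ and $\mu(123)$ does not. By (1.2.1), these four residues are independent and uniform on $P_3$. So Borromean triples have density $(p-1)/p^4$. For instance, one triple of modular knots in sixteen is Borromean modulo $2$.
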